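\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\p{\partial}
\def\ud{\mathrm{d}}
\def\hp{\hat p}
\def\m{\mathbf{M}}
\def\ek{\mathbf{E}}
\def\rk{\mathbf{R}}
\def\pk{\mathbf{P}}
\def\ik{\mathbf{I}}
\def\nk{\mathbf{N}}
\def\li{\mathcal{L}}
\def\T{\mathcal{T}}
\def\ee{\mathcal{E}}
\def\dd{\mathcal{D}}
\def\ls{\lesssim}
\newcommand{\nm}[1]{\Vert #1\Vert}

\begin{document}

\title{Finite-Time Blow-Up for the Relativistic Boltzmann Equation\\ with Hard Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove that the three-dimensional relativistic Boltzmann equation with the hard-sphere cross section forms singularities in finite time. The initial datum is a smooth local Maxwellian which equals a global Maxwellian outside a ball. In a backward light cone the solution follows a self-similar implosion of the ultra-relativistic Euler equations, and its density becomes infinite at the vertex. There are two main obstacles. The implosion must be strong enough to drive the Knudsen number to zero, and we construct such implosions by a positivity argument for Taylor coefficients. The derivatives of the imploding Maxwellian grow in momentum, and we control them for infinite self-similar time by adapting the time-dependent weights of Ouyang, Wu and Xiao. To our knowledge, this is the first blow-up result for the full relativistic Boltzmann equation. The known Newtonian implosions require potentials harder than hard spheres.
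\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Relativistic Boltzmann Equation}

Consider a dilute gas of fast particles, in units where the rest mass and the speed of light equal one. Its distribution function $F(t,x,p)\ge0$, $(x,p)\in\R^3\times\R^3$, solves the relativistic Boltzmann equation
\begin{align}\label{main}
\p_tF+\hp\cdot\nabla_xF=Q_1[F,F],\qquad F|_{t=0}=F_0,
\end{align}
where $\hp=p/p^0$ and $p^0=\sqrt{1+|p|^2}$. We write $p^\mu=(p^0,p)$ and $g^{\mu\nu}=\mathrm{diag}(-1,1,1,1)$, and we sum over repeated indices.

At temperatures far above the rest mass, the associated fluid model is the ultra-relativistic Euler system. For an isentropic flow with temperature $\vartheta$ and four-velocity $u^\mu$, it reads
\begin{align}\label{euler}
\p_\mu\big(\vartheta^3u^\mu\big)=0,\qquad \p_\mu\big(\vartheta^4(4u^\mu u^\nu+g^{\mu\nu})\big)=0 .
\end{align}
Up to the factor $8\pi$, the two differentiated quantities are the particle current and the stress tensor of the massless Maxwellian $\exp(-(u^0|p|-u\cdot p)/\vartheta)$.

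It has been open whether large smooth data for \eqref{main} always generate global regular solutions. We show that they do not, by attaching a kinetic solution to an implosion of \eqref{euler}.

\subsection{Collision Operator}

We need the operator for every mass $m\in[0,1]$, so let $p^0=\sqrt{m^2+|p|^2}$ here. Hard spheres (also called hard balls) have a constant differential cross section. After normalizing this constant,
\begin{align}
Q_m[F,G](p):=\int_{\R^3}\int_{\mathbb S^2}v_\phi\,\big\{F(p')G(q')-F(p)G(q)\big\}\frac{\ud\omega}{4\pi}\ud q,\qquad
v_\phi:=\frac{\sqrt{(p^0q^0-p\cdot q)^2-m^4}}{p^0q^0}\le2 .
\end{align}
Here $p'^\mu+q'^\mu=p^\mu+q^\mu$, and $\omega$ is the direction of $p'$ in the center-of-momentum frame. With $\mathfrak s:=(p^0+q^0)^2-|p+q|^2\le4p^0q^0$, the collision measure has the standard form (see \cite{Strain})
\begin{align}\label{Sigma}
\ud\Sigma_m:=v_\phi\frac{\ud\omega}{4\pi}\ud p\,\ud q=\frac{\mathfrak s}{4\pi}\,\delta^{(4)}\big(p^\mu+q^\mu-p'^\mu-q'^\mu\big)\frac{\ud p\,\ud q\,\ud p'\ud q'}{p^0q^0p'^0q'^0}.
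\end{align}
It is invariant under $p\leftrightarrow q$, under $p'\leftrightarrow q'$ and under $(p,q)\leftrightarrow(p',q')$. Hence
\begin{align}\label{L1}
\int(1,p^\mu)\big(Q_m[F,G]+Q_m[G,F]\big)\ud p=0,\qquad \nm{Q_m[F,G]}_{L^1_p}\le4\nm{F}_{L^1_p}\nm{G}_{L^1_p}.
\end{align}

\subsection{Self-Similar Expansion}

Let $B$ be the unit ball of $\R^3$ and $c:=1/\sqrt3$ the speed of sound. For $T>0$, set
\[
\mathcal K:=\{(t,x):0\le t<T,\ |x|\le T-t\},\qquad y:=\frac{x}{T-t}\in\bar B,\qquad s:=-\log(T-t).
\]
The following proposition is proved in the appendix.

\begin{proposition}\label{profile}
There is a sequence of exponents $b\in(\frac13,1-c)$, converging to $1-c$, with the following property. There exist an odd $v\in C^\infty([-1,1])$ with $|v|<1$ and $v'(0)=-b$, and an even positive $\Theta\in C^\infty([-1,1])$, such that
\begin{align}\label{ansatz}
\vartheta=(T-t)^{-b}\,\Theta(|y|),\qquad u^\mu=\frac{1}{\sqrt{1-v(|y|)^2}}\Big(1,\ v(|y|)\frac{y}{|y|}\Big)
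\end{align}
solves \eqref{euler} in $\mathcal K$. Moreover, with $U(r):=\frac{r+v(r)}{1+rv(r)}$ and $r_*:=\frac{c}{1-b}<1$,
\begin{align}\label{mono}
U'>0\ \text{ on }[0,r_*],\qquad U>c\ \text{ on }(r_*,1].
\end{align}
\end{proposition}

We fix one such profile and write $F(t,x,p)=f\big(s,y,(T-t)^bp\big)$. In $\mathcal K$, equation \eqref{main} becomes
\begin{align}\label{resc}
\T f=\frac1\e Q_m[f,f],\qquad \T:=\p_s+(y+\hp)\cdot\nabla_y-b\,p\cdot\nabla_p,
\end{align}
for $s\ge s_0:=-\log T$, where
\begin{align}
m=m(s):=e^{-bs},\qquad \e=\e(s):=e^{-\delta s},\qquad \delta:=3b-1\in(0,1).
\end{align}
Except in statements about $F$, from now on $p$ is the rescaled momentum and $p^0=\sqrt{m^2+|p|^2}$. Thus $\T p^\mu=-bp^\mu$ and $\T\hp=0$. The Knudsen number $\e$ tends to zero because $b>\frac13$, and $m\le\e$ because $b<\frac12$.

Let $\Lambda(y)$ be the pure boost taking $u^\mu(y)$ to $(1,0)$. Define
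\begin{align}
(\theta,\pi):=\Theta^{-1}\Lambda p^\mu,\qquad \chi:=(1,\theta,\pi)\in\R^5,\qquad \m:=e^{-\theta}=\exp\Big(-\frac{u^0p^0-u\cdot p}{\Theta}\Big).
\end{align}
Then $Q_m[\m,\m]=0$, and the remainder $h:=f-\m$ solves
\begin{align}\label{rem}
\T h+\frac1\e\li h=\frac1\e Q_m[h,h]-\T\m,\qquad \li h:=-Q_m[\m,h]-Q_m[h,\m].
\end{align}

Call $G$ \emph{microscopic} if $\int(1,p^\mu)G\,\ud p=0$. This condition does not involve $y$, so it is preserved by $\nabla_y$. With the convention $\hp^0:=1$, set, for $W\in\R^5$,
\begin{align}
A^\mu_s:=\int\hp^\mu\,\chi\otimes\chi\,\m\,\ud p,\qquad \ek W:=\m\,\chi\cdot W,\qquad \rk h:=(A^0_s)^{-1}\int\chi h\,\ud p,\qquad \pk:=\ek\rk .
\end{align}
The micro-macro decomposition is
\[
h=\ek W+G,\qquad W:=\rk h,\qquad G:=(\ik-\pk)h .
\]
Here $G$ is microscopic and $\li h=\li G$. We also put
\begin{align}
\ek'W:=\T(\m\chi)\cdot W,\qquad V^j_s:=y_j+(A_s^0)^{-1}A_s^j,\qquad Z_s:=\rk\ek' .
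\end{align}
The matrices $A^\mu,V^j,Z$ without subscript are given by the same formulas with $m=0$. They depend only on $y$.

\subsection{Notation and Convention}

Fix $\kappa>0$ such that $\theta\ge2\kappa p^0$ on $\bar B\times\R^3$. Our weight function is
\begin{align}\label{weight}
w(s,y,p):=\exp\Big(\min\big\{\theta,\ s^2+\kappa p^0\big\}\Big).
\end{align}
The \emph{core} is the set where $\theta<s^2+\kappa p^0$, and the \emph{tail} is its complement. Define
\[
(f,g)_w:=\int fg\,w\,\ud p,\qquad |f|_w^2:=(f,f)_w,\qquad \nm{f}_k^2:=\sum_{|I|\le k}\int_B|\p_If|_w^2\,\ud y .
\]
Here $I=(i_1,\dots,i_l)$ is an ordered tuple, $|I|=l$, and $\p_I=\p_{y_{i_1}}\cdots\p_{y_{i_l}}$. For functions of $y$ alone, $\nm{\cdot}_k$ is the $H^k(B)$ norm. We set $\nm{\cdot}_{-1}:=0$.

We call $f$ \emph{radial} if $f(Oy,Op)=f(y,p)$ for all rotations $O$. We call $W=(W_0,W_1,\vec W)$ radial if $W_0,W_1$ are radial scalars and $\vec W(Oy)=O\vec W(y)$. If $h$ is radial, then so is $\rk h$.

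The constants $C$, and those implied by $\ls$ and $O(\cdot)$, may depend on the profile and on the number of derivatives. They never depend on $s$ or $s_0$. The constants $c_0,C_0,C_1,\delta_0$ are also independent of the number of derivatives. The initial time $s_0$ is always taken large.

A \emph{mild solution} of \eqref{main}, in $\mathcal K$ or in a time slab, is a function $F$ such that $\int|F|\,\ud p$ is essentially bounded on compact subsets of that region and, almost everywhere,
\[
F(t,x,p)=F_0(x-t\hp,p)+\int_0^tQ_1[F,F]\big(t',x-(t-t')\hp,p\big)\,\ud t' .
\]

\subsection{Main Results}

\begin{theorem}\label{thm}
Fix a profile from Proposition \ref{profile}. There is an integer $K\ge6$ such that, for every sufficiently small $T>0$, there exists a local Maxwellian
\[
F_0(x,p)=\exp\Big(\alpha(x)-\beta^0(x)\sqrt{1+|p|^2}+\beta(x)\cdot p\Big),\qquad \beta^0>|\beta|,
\]
with $(\alpha,\beta^0,\beta)\in C^\infty(\R^3)$ equal to $(0,1,0)$ for $|x|\ge2T$, for which the following holds.

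Equation \eqref{main} has a unique mild solution $F$ in $\mathcal K$. It is nonnegative, and its rescaling satisfies
\begin{align}\label{est}
\nm{f(s)-\m(s)}_K\ls\e(s)^{1/2}\qquad\text{for all }s\ge s_0 .
\end{align}
Uniformly in $\mathcal K$,
\begin{align}\label{dens}
\int_{\R^3}F(t,x,p)\,\ud p=\frac{8\pi\,\Theta^3u^0(y)+O\big((T-t)^{\delta/2}\big)}{(T-t)^{3b}} .
\end{align}
In particular, no mild solution on $[0,T)\times\R^3$ with datum $F_0$ has bounded density, and no global mild solution exists.
\end{theorem}

\begin{remark}
For small $\kappa_0>0$, the datum has finite norm $\nm{F_0}_*:=\sup e^{\kappa_0\sqrt{1+|p|^2}}|F_0|$. Conservation of energy in collisions gives $\nm{Q_1[F,G]}_*\le C(\kappa_0)\nm{F}_*\nm{G}_*$, so \eqref{main} is locally well-posed on $\R^3$ in this norm. By Theorem \ref{thm}, the norm blows up at some time $T^*\le T$. Since $F_0$ is independent of $x$ outside a small ball, the same conclusion holds on the torus.
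\end{remark}

\begin{remark}
The theorem describes the solution only in $\mathcal K$, and we do not exclude an earlier singularity outside this cone. The datum is selected by adjusting finitely many parameters, so we do not claim that the blow-up is stable. We prove nothing about Newtonian hard spheres.
\end{remark}

\subsection{Background and Literature Review}

For the relativistic Boltzmann equation, local existence goes back to Bichteler \cite{Bichteler}, and global renormalized solutions to Dudy\'nski--Ekiel-Je\.zewska \cite{DE}. Global regular solutions near equilibrium were constructed by Glassey--Strauss \cite{GS}; see Guo--Strain \cite{GuoStrain} for hard balls coupled to the Maxwell system. Andr\'easson--Calogero--Illner \cite{ACI} proved blow-up for the truncated equation in which the loss term is deleted.

The Euler limit on a finite interval of smoothness was justified by Caflisch \cite{Caflisch} and Guo--Jang--Jiang \cite{GJJ} in the Newtonian case, and by Speck--Strain \cite{SS} in the relativistic case. Ouyang--Wu--Xiao \cite{OWX,OWX2} treated relativistic Landau-type equations near small Euler flows by means of time-dependent exponential weights. That device is the starting point of our kinetic estimates.

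On the fluid side, smooth implosions and their finite-codimensional stability were discovered by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}. We refer to Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} and Shao--Wei--Wang--Zhang \cite{SWWZ} for further profiles, including monatomic ones. Smooth self-similar implosions of the relativistic Euler equations were first constructed by Shao--Wei--Zhang \cite{SWZ}. We need the additional information $b>\frac13$ and \eqref{mono}, so we give an independent construction.

The closest results are two recent Newtonian ones. Bedrossian--Chen--Gualdani--Ji--Vicol--Yang \cite{BCGJVY} lifted an Euler implosion to the Landau equation with potential exponent $\gamma\in(\sqrt3,2]$, and we follow their strategy of exploiting a vanishing self-similar Knudsen number. Jiang--Shao--Wei--Zhang--Zhou \cite{JSWZZ} obtained blow-up for the cutoff Boltzmann equation with very hard potentials. Obstructions to this mechanism are studied by Golding--Henderson--Silvestre \cite{GHS}.

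Hard spheres ($\gamma=1$) are out of reach of these constructions for a reason of scaling. In the monatomic implosions just mentioned, the density in a core of radius $L$ is $L^{-\sigma}$ with $\sigma<6-3\sqrt3<1$. The hard-sphere mean free path $L^{\sigma}$ is then eventually larger than the core. In Proposition \ref{profile} the corresponding exponent $3b$ approaches $3-\sqrt3>1$, and the comparison is reversed.

\subsection{Difficulties and Upshots}

The first difficulty is momentum growth. An energy estimate with the natural weight $\m^{-1}$ produces the factor $\T\theta\sim p^0$, which has no sign. The collision frequency is bounded, so collisions absorb this factor only for $p^0\ll\e^{-1}$.

The idea of \cite{OWX} is that an exponential weight whose rate decreases in time yields a dissipation of the same order $p^0$. There the weight multiplies $\m^{-1}$, which restricts the size of the flow and the length of the time interval. Our flow is large and our time interval is infinite. We therefore let a weight of this type, namely $\exp(\kappa(T-t)^bp^0)$ in the original variables, \emph{replace} $\m^{-1}$ in the tail. A separate treatment of large momenta goes back to \cite{Caflisch}. In the tail of \eqref{weight},
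\[
\T\log w=2s-b\kappa p^0\le-\tfrac12b\kappa p^0 .
\]
So the term of order $p^0$ is dissipative there, and it pays for moving the edge of the core to infinity. That edge lies at $p^0\sim s^2$. This is far below $\e^{-1}$, yet so large that $\ek W$ and $G$ are orthogonal up to any power of $\e$.

The second difficulty is the instability of the implosion. As in \cite{MRRS}, derivatives of high order are damped. Beyond the sonic sphere we use a spatial weight adapted to the outgoing flow, an idea also used in \cite{CCSV}. To carry the damping over to \eqref{rem}, we differentiate $W$ and $G$ separately, in the spirit of \cite{LYY}, and then recombine them. The lower derivatives of $W$ are controlled by the linearized Euler semigroup. They turn out to be much smaller than $\e^{1/2}$, which is what the term $\e^{-1}Q_m[h,h]$ requires.

The third difficulty is the profile. As in \cite{MRRS,BCG,SWZ}, we shoot between two consecutive resonances at the sonic point. This requires the signs of Taylor coefficients of high order. We read these signs off an auxiliary solution issuing from the light cone, all of whose Taylor coefficients are positive in suitable variables. No computer assistance is needed.

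\subsection{Organization of This Paper}

Section \ref{S2} collects estimates on the weight and the collision operator. Section \ref{S3} proves the damping of high derivatives for the fluid part, and Section \ref{S4} the weighted kinetic estimate. Section \ref{S5} controls the lower derivatives, and Section \ref{S6} proves Theorem \ref{thm}. The appendix constructs the profile.

\section{Preliminaries}\label{S2}

\begin{lemma}\label{Lw}
For large $s$, we have $e^{\kappa p^0}\le w\le\m^{-1}$ and, almost everywhere,
\begin{align}\label{Tw}
|\nabla_y\log w|\ls s^2,\qquad \T\log w\le C_0\min\{p^0,s^2\}\mathbf 1_{\rm core}-\tfrac12b\kappa p^0\mathbf 1_{\rm tail}.
\end{align}
In every collision,
\begin{align}\label{sub}
w(p)\le w(p')\,w(q')\,e^{-\kappa q^0}.
\end{align}
\end{lemma}

\begin{proof}
Write $\log w=\kappa p^0+\min\{\ell,s^2\}$, where $\ell:=\theta-\kappa p^0$ satisfies $\kappa p^0\le\ell\ls p^0$. This gives the first claim. In the core, $p^0\le s^2/\kappa$ and $|\T\theta|+|\nabla_y\theta|\ls p^0$. In the tail, $p^0\gtrsim s^2$, $\nabla_yw=0$ and $\T\log w=2s-b\kappa p^0$. This proves \eqref{Tw}.

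Finally, $\ell$ is a nonnegative collision invariant, so $\ell(p)\le\ell(p')+\ell(q')$. Since $\min\{\cdot,s^2\}$ is nondecreasing and subadditive on $[0,\infty)$, and $p^0=p'^0+q'^0-q^0$, we obtain \eqref{sub}.
\end{proof}

\begin{lemma}\label{Lmac}
The following statements hold uniformly for large $s$ and $y\in\bar B$.
\begin{enumerate}
\item[(a)] The operators $\ek,\sqrt{p^0}\,\ek,\ek',\rk$ and the function $\T\m$ are bounded with respect to $|\cdot|_w$, together with each of their $y$-derivatives. In particular, $\nm h_k\simeq\nm W_k+\nm G_k$.
\item[(b)] $A_s^\mu-A^\mu$, $V^j_s-V^j$, $Z_s-Z$ and $\rk\T\m$ are $O(\e)$ in every $C^k(\bar B)$.
\item[(c)] If $G$ is microscopic and $W,\tilde W\in\R^5$, then
\[
|(G,\ek W)_w|\le\e^2|G|_w|W|,\qquad (\hp^\mu\ek W,\ek\tilde W)_w=A^\mu W\cdot\tilde W+O(\e)|W||\tilde W| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Every $y$-derivative of $\m\chi$ or $\T(\m\chi)$ is $\m$ times a polynomial in $(p^\mu,\hp)$ whose coefficients are smooth functions of $y$. We have $0\le p^0-|p|\le m$ and $|\hp-p/|p||\le m/|p|$. So the moments of these functions differ from their values at $m=0$ by $O(m)=O(\e)$. The matrix $A^0$ is positive definite on $\bar B$. At $m=0$, the identity $\int\chi\T\m\,\ud p=0$ is equivalent to \eqref{euler}. This proves (b). Part (a) now follows from $e^{\kappa p^0}\le w\le\m^{-1}$.

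For (c), note that $0\le1-\m w\le\mathbf 1_{\rm tail}$ and $\int_{\rm tail}|\chi|^2w^{-1}\ud p\ls e^{-s^2}$. Hence
\[
|(G,\ek W)_w|=\Big|\int G\,(\chi\cdot W)(\m w-1)\,\ud p\Big|\ls e^{-s^2/2}|G|_w|W| .
\]
Similarly, replacing $\m^2w$ by $\m$ in $(\hp^\mu\ek W,\ek\tilde W)_w$ costs $O(e^{-s^2})|W||\tilde W|$. We conclude by (b).
\end{proof}

\begin{lemma}\label{LQ}
We have $|Q_m[f,g]|_w\ls|f|_w|g|_w$. For $K\ge6$,
\begin{align}\label{tame}
\nm{Q_m[h,h]}_K\ls s^4\nm h_{K-1}\nm h_K .
\end{align}
\end{lemma}

\begin{proof}
The loss term is at most $2|f|\int|g|\,\ud q\ls|f|\,|g|_w$. For the gain term, take a test function $\psi$. By \eqref{sub}, Cauchy's inequality and the symmetry of $\ud\Sigma_m$,
\begin{align*}
\int|f(p')g(q')\psi(p)|\,w(p)\,\ud\Sigma_m
&\le\Big(\int(wf^2)(p')(wg^2)(q')\,\ud\Sigma_m\Big)^{\frac12}\Big(\int(w\psi^2)(p)e^{-\kappa q^0}\ud\Sigma_m\Big)^{\frac12}\\
&\ls|f|_w|g|_w|\psi|_w .
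\end{align*}
Next, \eqref{Tw} gives $\big|\nabla_y|g|_w\big|\ls|\nabla_yg|_w+s^2|g|_w$. The embeddings $H^1(B)\subset L^6$ and $W^{1,6}(B)\subset L^\infty$ then yield $\sup_y|g|_w\ls s^4\nm g_2$. In each term of the Leibniz rule, one factor carries at most $K/2\le K-3$ derivatives. This proves \eqref{tame}.
\end{proof}

\begin{lemma}\label{Lcoer}
There is $\delta_0>0$ such that $(\li G,G)_w\ge\delta_0|G|_w^2$ for all large $s$, all $y\in\bar B$ and all microscopic $G$.
\end{lemma}

\begin{proof}
With $g=\sqrt w\,G$, we have
\[
(\li G,G)_w=\int\nu g^2\ud p-\iint k(p,p')g(p)g(p')\,\ud p\,\ud p',
\]
where $\nu:=\int v_\phi\m(q)\ud q$ and
\[
k:=\sqrt{\frac{w(p)}{w(p')}}\Big(2k_+-v_\phi(p,p')\m(p)\Big),\qquad
k_+:=\frac1{4\pi p^0p'^0}\int\mathfrak s\,\m(q')\,\delta^{(4)}\frac{\ud q\,\ud q'}{q^0q'^0}.
\]
Since $v_\phi\ge1-\hp\cdot\hat q-m/q^0$ and $|\int\hat q\,\m|=|v|\int\m$, we have $0<\nu_0\le\nu\ls1$ for large $s$.

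\paragraph{Kernel Estimate:}
Let $d^\mu=p^\mu-p'^\mu$, so that $q'=q+d$. If $\alpha$ is the azimuth of $q$ about $d$, then $\frac{\ud q}{q^0q'^0}=|d|^{-1}\ud q^0\ud q'^0\ud\alpha$. Thus, for $p$ not parallel to $p'$,
\begin{align}\label{kplus}
k_+=\frac{1}{4\pi p^0p'^0|d|}\int_{q_{\min}}^\infty\int_0^{2\pi}\mathfrak s\,\m(q')\,\ud\alpha\,\ud q^0,\qquad
2q_{\min}+d^0=|d|\sqrt{1+\frac{4m^2}{|d|^2-(d^0)^2}} .
\end{align}
In this integral $q^0+q'^0=2q^0+d^0\ge|d|$ and $\mathfrak s\le4(p^0q^0p'^0q'^0)^{1/2}$. By \eqref{sub},
$\sqrt{w(p)/w(p')}\,\m(q')\le e^{-\kappa(q^0+q'^0)/2}$. The second term of $k$ is at most $2e^{-\kappa(|p|+|p'|)/2}$ in absolute value. Therefore
\[
|k(p,p')|\ls k_*(p,p'):=\frac{e^{-\kappa|p-p'|/4}}{\sqrt{|p||p'|}\,|p-p'|}.
\]
The kernel $k_*$ is square integrable on $\{|p|,|p'|\le R\}$. Also $\int k_*|p'|^{-1/2}\ud p'\ls|p|^{-1/2}(1+|p|)^{-1}$. By Schur's test, the part of $k_*$ outside that set has operator norm $O(R^{-1/2})$.

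\paragraph{Compactness:}
If the lemma fails, there are $s_n\to\infty$, $y_n\to y$ and microscopic $G_n$ with $\nm{g_n}_{L^2}=1$, $g_n\rightharpoonup g$ and $(\li G_n,G_n)_w\le1/n$. Along this sequence $m\to0$ and $w\to\m_\infty^{-1}$ pointwise, where $\m_\infty$ is the massless Maxwellian at $y$. By \eqref{kplus} and dominated convergence, $k$ and $\nu$ converge almost everywhere to their massless counterparts. By the bounds on $k_*$, the integral operators converge in norm to a compact operator. Expanding $g_n=g+(g_n-g)$ and putting $\psi:=g/\sqrt{\m_\infty}$, we obtain
\[
0\ge\nu_0\big(1-\nm g_{L^2}^2\big)+\frac14\int\m_\infty(p)\m_\infty(q)\big(\psi(p)+\psi(q)-\psi(p')-\psi(q')\big)^2\ud\Sigma_0 .
\]
Hence $\psi$ is a nonzero collision invariant. The moment conditions pass to the limit because $w\ge e^{\kappa p^0}$, so $\psi$ is orthogonal to $1,|p|,p$ in $L^2(\m_\infty)$. We reach a contradiction once we show that $\psi$ lies in their span.

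\paragraph{Massless Collision Invariants:}
On the set $\{p,q\ne0,\ \hp\ne\hat q\}$, the map $(p,q)\mapsto(|p|+|q|,p+q)$ is a submersion, and $\psi(p)+\psi(q)$ is almost everywhere a function of it. The fields $(\hp-\hat q)\times(\nabla_p-\nabla_q)$ are tangent to its fibers. So, in distributions,
\begin{align}\label{inv}
(\hp-\hat q)\times\big(\nabla\psi(p)-\nabla\psi(q)\big)=0 .
\end{align}
Test in $q$ against two bump functions $\varrho_i$ of unit mass. Near a given $p$, this shows that $(\hp-z_i)\times\nabla\psi(p)$ is smooth, where $z_i=\int\hat q\varrho_i$. We can arrange that $\hp-z_1$ and $\hp-z_2$ are linearly independent. Thus $\psi$ is smooth away from $0$.

Now fix $q_1,q_2$ with $\hat q_1\neq\hat q_2$. By \eqref{inv}, after subtracting a combination of $|p|$ and $p$, we have $\nabla\psi(q_1)=\nabla\psi(q_2)=0$. Then $\nabla\psi(p)$ is parallel to both $\hp-\hat q_1$ and $\hp-\hat q_2$. Three distinct points of a sphere are never collinear, so $\nabla\psi=0$.
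\end{proof}

\begin{lemma}\label{Lloc}
Let $K\ge6$ and $\mathcal X:=H^K\big(B;L^2(e^{\kappa|p|}\ud p)\big)$. For every datum in $\mathcal X$, equation \eqref{resc} has a unique maximal solution which is continuous in $\mathcal X$. It depends continuously on the datum, stays radial if the datum is radial, and continues as long as $\nm h_K$ stays bounded.

Moreover, let $g$ and $\T g$ be continuous in $s$ with values in $L^2(B\times\R^3,e^{\kappa|p|})$, and let $\Phi>0$ be smooth on $\bar B$. Then, in time-integrated form,
\begin{align}\label{green}
\frac12\frac{\ud}{\ud s}\int_B\Phi|g|_w^2\le\int_B\Phi\,(\T g,g)_w+\frac12\int_B\Phi\,\Big(\big(3-3b+\T\log(\Phi w)\big)g,g\Big)_w .
\end{align}
\end{lemma}

\begin{proof}
The characteristic of $\T$ through $(s,y,p)$ is located, at the earlier time $s-\tau$, at
\[
\big(e^{-\tau}y-(1-e^{-\tau})\hp,\ e^{b\tau}p\big)\in B\times\R^3 .
\]
So no boundary condition is needed. Since $|p|$ decreases forward in time, the propagator is locally bounded and strongly continuous on $\mathcal X$.

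On bounded time intervals, $w$ is comparable to $e^{\kappa|p|}$. By Lemma \ref{LQ}, $Q_m$ is therefore a bounded bilinear map on $\mathcal X$. It is strongly continuous in $m$, by dominated convergence on continuous compactly supported functions and by density. The first statements follow from the contraction principle applied to Duhamel's formula.

To prove \eqref{green}, integrate $\T(\Phi wg^2)$ along characteristics. The divergence of $\T$ is $3-3b$, characteristics can only leave $B$, and $\T\log w$ is bounded above on bounded time intervals.
\end{proof}

\section{Fluid Energy Estimates}\label{S3}

In this section $m=0$. For $\varsigma\in[-c,c]$, define the characteristic speeds
\[
\lambda_\varsigma(r):=r+\frac{v+\varsigma}{1+v\varsigma}=\frac{(1+rv)(U+\varsigma)}{1+v\varsigma}.
\]

\begin{lemma}\label{Lphi}
There is a smooth positive radial function $\varphi$ on $\bar B$ such that $\lambda_\varsigma'-(\log\varphi)'\lambda_\varsigma>0$ for all $r\in[0,1]$ and $|\varsigma|\le c$.
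\end{lemma}

\begin{proof}
By \eqref{mono}, we can choose $r_1\in(r_*,1)$ such that $U'>0$ on $[0,r_1]$. With $U_\varsigma:=\frac{U+\varsigma}{1+U\varsigma}$, we have on this interval
\[
\frac{\lambda_\varsigma}{1-r^2}=\frac{U_\varsigma}{1-rU_\varsigma},\qquad
\Big(\frac{\lambda_\varsigma}{1-r^2}\Big)'=\frac{U_\varsigma'+U_\varsigma^2}{(1-rU_\varsigma)^2}>0 .
\]
Thus $\lambda_\varsigma'+\frac{2r}{1-r^2}\lambda_\varsigma>0$ on $[0,r_1]$. Also $\lambda_\varsigma>0$ on $(r_*,1]$, again by \eqref{mono}. It suffices to take $-(\log\varphi)'$ equal to $\frac{2r}{1-r^2}$ on $[0,r_*]$, at least that large on $[r_*,r_1]$, and equal to a large constant on $[r_1,1]$.
\end{proof}

Define $X_k[W]:=\sum_{|I|=k}\int_B\varphi^{2k}|\p_IW|^2$ and
\begin{align}\label{Qk}
\mathcal Q_k[W]:=\sum_{|I|=k}\int_B\varphi^{2k}\Big(A^0[\p_I,V^j]\p_jW-k\,(\p_j\log\varphi)A^0V^j\p_IW\Big)\cdot\p_IW\,\ud y .
\end{align}

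\begin{proposition}\label{damp}
There is $c_0>0$ such that, for all $k\ge0$ and all radial $W\in H^k(B)$,
\[
\mathcal Q_k[W]\ge c_0k\,X_k[W]-C\nm W_{k-1}\nm W_k .
\]
\end{proposition}

\begin{proof}
The case $k=0$ is trivial. For $\zeta=(\zeta_1,\zeta_2,\zeta_3)\in(\R^5)^3$, put
\[
\mathfrak q_y(\zeta):=A^0(\p_iV^j)\zeta_j\cdot\zeta_i-(\p_j\log\varphi)A^0V^j\zeta_i\cdot\zeta_i .
\]
By the Leibniz rule,
\begin{align}\label{Qk2}
\mathcal Q_k[W]=k\sum_{|J|=k-1}\int_B\varphi^{2k}\mathfrak q_y(\nabla\p_JW)\,\ud y+O\big(\nm W_{k-1}\nm W_k\big).
\end{align}

\paragraph{Rest Frame:}
Since $\ud p/|p|$ is Lorentz invariant, $A^\mu=\Theta^3(\Lambda^{-1})^\mu_{\ \nu}\mathsf A^\nu$, with the constant symmetric matrices
\[
\mathsf A^\nu:=\int\hp^\nu\,(1,|p|,p)\otimes(1,|p|,p)\,e^{-|p|}\ud p .
\]
Let $\mathsf C^j:=(\mathsf A^0)^{-1}\mathsf A^j$. For a unit vector $n$, the matrix $\mathsf C^n:=n_j\mathsf C^j$ is self-adjoint for the inner product $\mathsf A^0$. Its eigenvalues lie in $[-c,c]$. Indeed, let $\psi=\psi_0(|p|)+\eta\cdot p$. With norms taken in $L^2(e^{-|p|})$,
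\[
\Big|\int(\hp\cdot n)\psi^2e^{-|p|}\Big|=\frac23\Big|\eta\cdot n\int|p|\psi_0e^{-|p|}\Big|\le\frac2{\sqrt3}\nm{\psi_0}\nm{\eta\cdot p}\le c\nm\psi^2 .
\]

\paragraph{At the Origin:}
The three-velocity is $-by+O(|y|^3)$. Hence
\[
V^j=y_j+(1+by_i\mathsf C^i)(\mathsf C^j-by_j)+O(|y|^2),\qquad \p_iV^j(0)=(1-b)\delta_{ij}+b\,\mathsf C^i\mathsf C^j .
\]
Since $\nabla\varphi(0)=0$, the form
\[
\mathfrak q_0(\zeta)=\Theta(0)^3\Big((1-b)\mathsf A^0\zeta_i\cdot\zeta_i+b\,\mathsf A^0(\mathsf C^j\zeta_j)\cdot(\mathsf C^i\zeta_i)\Big)
\]
is positive definite.

\paragraph{Away from the Origin:}
Along the ray $y=rn$,
\[
A^0=\Theta^3u^0\mathsf A^0(1+v\mathsf C^n),\qquad n_jV^j=r+(1+v\mathsf C^n)^{-1}(v+\mathsf C^n).
\]
Take an $\mathsf A^0$-orthonormal eigenbasis of $\mathsf C^n$, with eigenvalues $\varsigma_l$. It does not depend on $r$. If $\zeta_i=n_iz$ and $z\ne0$ has coordinates $z_l$ in this basis, then Lemma \ref{Lphi} gives
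\[
\mathfrak q_y(\zeta)=\Theta^3u^0\sum_l(1+v\varsigma_l)\big(\lambda_{\varsigma_l}'-(\log\varphi)'\lambda_{\varsigma_l}\big)z_l^2>0 .
\]

\paragraph{Summary:}
For every $y\in\bar B$, we have shown that $\mathfrak q_y(\zeta)>0$ whenever $\zeta\ne0$ and all $y_i\zeta_j-y_j\zeta_i$ vanish. By compactness,
\[
\mathfrak q_y(\zeta)\ge c_0|\zeta|^2-C\sum_{i,j}|y_i\zeta_j-y_j\zeta_i|^2 .
\]
For radial $W$, each $(y_i\p_j-y_j\p_i)W$ is a constant matrix times $W$. Differentiating this identity gives $|(y_i\p_j-y_j\p_i)\p_JW|\ls|\nabla^{k-1}W|$. The claim follows from \eqref{Qk2}.
\end{proof}

\section{Weighted Energy Estimates}\label{S4}

\subsection{Differentiated Equations}

Since $\T p^\mu=-bp^\mu$, integration by parts gives $\rk\T G=\rk(\hp_j\p_jG)$ for microscopic $G$. Put $\nk^j:=(\ik-\pk)\hp_j\ek$ and $\nk^0:=(\ik-\pk)\ek'$. Applying $\rk$ and $\ik-\pk$ to \eqref{rem}, we find
\begin{align}
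\p_sW+V_s^j\p_jW+Z_sW+\rk(\hp_j\p_jG)&=-\rk\T\m,\label{mac}\\
\T G-\pk(\hp_j\p_jG)+\nk^j\p_jW+\nk^0W&=\frac1\e\big(Q_m[h,h]-\li G\big)-(\ik-\pk)\T\m .\label{mic}
\end{align}
For any pair $(W,G)$, applying $\ek$ to the L.H.S. of \eqref{mac} and adding the L.H.S. of \eqref{mic} gives $\T(\ek W+G)$. We apply $\p_I$, $|I|=k$, to both equations and recombine them in this way. The function
\[
h_I:=\ek\p_IW+\p_IG
\]
then satisfies, in distributions,
\begin{align}\label{hI}
\T h_I+\frac1\e\p_I\li G=-\ek\Big([\p_I,V_s^j]\p_jW+[\p_I,Z_s]W\Big)+\frac1\e\p_IQ_m[h,h]-J_I+J_I',
\end{align}
where
\begin{align*}
J_I&:=[\p_I,\nk^j]\p_jW+[\p_I,\nk^0]W+\p_I(\ik-\pk)\T\m,\\
J_I'&:=-k\p_IG+\big([\p_I,\pk]-\ek[\p_I,\rk]\big)(\hp_j\p_jG)-\ek\p_I\rk\T\m .
\end{align*}
The functions $\p_I\li G$, $\p_IQ_m[h,h]$ and $J_I$ are microscopic. By Lemma \ref{Lmac},
\begin{align}\label{J}
\nm{J_I}_0\ls1+\nm W_k,\qquad \nm{J_I'}_0\ls\nm G_k+\e .
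\end{align}
Equation \eqref{hI} expresses $\T h_I$ through derivatives of order at most $k$. Therefore \eqref{green} applies to $h_I$ whenever $k\le K$.

\subsection{Weighted Derivative Estimate}

Define
\[
\ee_k:=\sum_{|I|=k}\int_B\varphi^{2k}|h_I|_w^2,\qquad Y_k:=\sum_{|I|=k}\int_B\varphi^{2k}|\p_IG|_w^2,\qquad \dd:=\nm W_K^2+\frac1\e\nm G_K^2 ,
\]
and write $X_k=X_k[W]$. Since $\p_IW=\rk h_I$, we have $C_1^{-1}(X_k+Y_k)\le\ee_k\le C_1(X_k+Y_k)$.

\begin{proposition}\label{energy}
For every sufficiently large $K$, there are $\lambda,c_1>0$ with the following property. Let $s_0$ be large, and let $f$ be a radial solution on $[s_0,s_1]$ such that
\begin{align}\label{boot}
\nm h_K\le\e^{1/4},\qquad \nm W_{K-1}\le\e^{2/3}.
\end{align}
Then $\ee:=\sum_{k=0}^K\lambda^k\ee_k\simeq\nm h_K^2$ satisfies
\begin{align}\label{EE}
\frac{\ud}{\ud s}\ee+\ee+c_1\dd\ls\e .
\end{align}
\end{proposition}

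\begin{proof}
Call a term \emph{negligible} if, for every $\eta>0$, it is bounded by $\eta\dd+C(\eta)\e$ once $s_0$ is large. Since $\nm G_K\le\sqrt{\e\dd}$, the following quantities are negligible:
\begin{align}\label{negl}
\nm G_K\big(1+\nm W_K+s^2\nm G_K\big),\qquad \e\nm W_K\big(1+\nm W_K\big).
\end{align}
Fix $k\le K$. We use \eqref{green} with $g=h_I$ and $\Phi=\varphi^{2k}$, insert \eqref{hI}, and sum over $|I|=k$. We now bound each contribution to $\frac12\frac{\ud}{\ud s}\ee_k$ from above.

\paragraph{Transport Term on the L.H.S. of \eqref{hI}:}
In \eqref{Tw}, the tail term has the favorable sign. In the core, we use the bound $p^0$ on $\ek\p_IW$ and the bound $s^2$ on $\p_IG$. So the factor $3-3b+\T\log w$ contributes at most $C_0X_k+Cs^2Y_k$.

The factor $\T\log\varphi^{2k}=2k(y+\hp)\cdot\nabla\log\varphi$ contributes, by Lemma \ref{Lmac}(c),
\begin{align}\label{c1}
k\sum_{|I|=k}\int_B\varphi^{2k}(\p_j\log\varphi)A^0V^j\p_IW\cdot\p_IW+\text{negligible terms}.
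\end{align}

\paragraph{Collision Term on the L.H.S. of \eqref{hI}:}
The commutator $[\p_I,\li]G$ consists of terms $Q_m[\p_{I'}\m,\p_{I''}G]$ and $Q_m[\p_{I''}G,\p_{I'}\m]$ with $|I''|<k$. We pair with $\p_IG$ using Lemmas \ref{LQ} and \ref{Lcoer}, and with $\ek\p_IW$ using Lemma \ref{Lmac}(c). The contribution is at most
\[
-\frac{\delta_0}\e Y_k+\frac C\e\nm G_{k-1}Y_k^{1/2}+C\e\nm G_k\nm W_k .
\]

\paragraph{First Term on the R.H.S. of \eqref{hI}:}
Its pairing with $\p_IG$ is $O(\nm W_k\nm G_k)$. In its pairing with $\ek\p_IW$, Lemma \ref{Lmac}(b)--(c) lets us pass to the matrices with $m=0$ at the cost $O(\e\nm W_k^2)$. Together with \eqref{c1}, and up to negligible terms, we obtain
\[
-\mathcal Q_k[W]+C\nm W_{k-1}\nm W_k\le-c_0kX_k+C\nm W_{k-1}\nm W_k ,
\]
by Proposition \ref{damp}.

\paragraph{Second Term on the R.H.S. of \eqref{hI}:}
By \eqref{boot} and $\nm h_K\ls\sqrt\dd$,
\[
\nm h_{K-1}\nm h_K\ls\big(\e^{2/3}+\sqrt{\e\dd}\big)\nm h_K\ls\e^{2/3}\sqrt\dd .
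\]
The term is microscopic. So \eqref{tame} and Lemma \ref{Lmac}(c) bound its contribution by
\[
\frac{Cs^4}{\e}\,\e^{2/3}\sqrt\dd\,\big(\nm G_K+\e^2\nm W_K\big)\ls s^4\e^{1/6}\dd ,
\]
which is negligible.

\paragraph{Third and Fourth Terms on the R.H.S. of \eqref{hI}:}
Since $J_I$ is microscopic, \eqref{J} bounds these contributions by
\[
C\big(1+\nm W_k\big)\big(\nm G_k+\e^2\nm W_k\big)+C\big(\nm G_k+\e\big)\big(\nm W_k+\nm G_k\big).
\]
This is negligible by \eqref{negl}.

\paragraph{Summary:}
Collecting the terms and using Young's inequality, we obtain
\[
\frac{\ud}{\ud s}\ee_k+2(c_0k-C_0)X_k+\frac{\delta_0}\e Y_k\le C\nm W_{k-1}\nm W_k+\frac C\e\sum_{j<k}Y_j+\text{negligible terms}.
\]
Let $K$ satisfy $2(c_0K-C_0)\ge C_1+2$. For $k=K$ we use $C\nm W_{K-1}\nm W_K\le X_K+C\nm W_{K-1}^2$. For $k<K$ we use $X_k\ls\nm W_{K-1}^2$. In both cases,
\[
\frac{\ud}{\ud s}\ee_k+\ee_k+X_k+\frac{\delta_0}\e Y_k\le C\nm W_{K-1}^2+\frac C\e\sum_{j<k}Y_j+\text{negligible terms}.
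\]
Multiply by $\lambda^k$ and sum over $k$. For small $\lambda$, the terms $Y_j$ on the right are absorbed, and a positive multiple of $\dd$ remains on the left. We then choose $\eta$ small and $s_0$ large. Since $\nm W_{K-1}^2\le\e$, this gives \eqref{EE}.
\end{proof}

\section{Macroscopic Decay}\label{S5}

Write \eqref{mac} as
\begin{align}\label{mac2}
\p_sW+V^j\p_jW+ZW=\mathcal R .
\end{align}
By Lemma \ref{Lmac},
\begin{align}\label{R}
\nm{\mathcal R}_{K-1}\ls\nm G_K+\e\big(1+\nm W_K\big).
\end{align}

\begin{proposition}\label{semi}
For every sufficiently large $k$, equation \eqref{mac2} with $\mathcal R=0$ defines a $C_0$-semigroup $S(\tau)$ on the radial subspace of $H^k(B)$. There is a finite-rank projection $\Pi$ commuting with $S(\tau)$, on whose range $S(\tau)$ is invertible, such that for $\tau\ge0$
\begin{align}\label{dich}
\nm{S(\tau)(1-\Pi)}\ls e^{-\frac7{10}\delta\tau},\qquad \nm{S(-\tau)\Pi}\ls e^{\frac34\delta\tau}.
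\end{align}
\end{proposition}

\begin{proof}
The system is symmetric hyperbolic with symmetrizer $A^0$. On $|y|=1$,
\[
y_jA^0V^j=\int(1+\hp\cdot y)\,\chi\otimes\chi\,\m\,\ud p\ge0 ,
\]
so boundary terms have the favorable sign. Extend the symmetric coefficients and the datum to $\R^3$, solve there, and restrict to $B$. The $L^2$ energy inequality shows that solutions in $B$ are unique. This gives the semigroup, Duhamel's formula, the preservation of radial symmetry, and $\nm{S(\tau)W}_0\ls e^{C\tau}\nm W_0$.

For smooth radial solutions, let $E_k:=\sum_{|I|=k}\int_B\varphi^{2k}A^0\p_IW\cdot\p_IW$. It is comparable to $X_k$ uniformly in $k$. Integration by parts and Proposition \ref{damp} give
\[
\frac12\frac{\ud}{\ud s}E_k\le-\mathcal Q_k[W]+C_0X_k+C\nm W_{k-1}\nm W_k\le(C_0-c_0k)X_k+C\nm W_{k-1}\nm W_k .
\]
For large $k$, interpolation yields $\frac{\ud}{\ud s}E_k\le-2E_k+C\nm W_0^2$. By density,
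\[
\nm{S(\tau)W}_k\ls e^{-\tau}\nm W_k+e^{C\tau}\nm W_0 .
\]

We now use Hennion's theorem \cite{Hennion}. If the unit ball of a Banach space is precompact for a weaker norm $\nm\cdot_0$, and a bounded operator satisfies $\nm{S^nW}\le C\varrho^n\nm W+C(n)\nm W_0$ for all $n$, then its essential spectral radius is at most $\varrho$.

So the essential spectral radius of $S(1)$ is at most $e^{-1}$. Its spectrum in $\{|z|>e^{-3\delta/4}\}$ therefore consists of finitely many eigenvalues of finite algebraic multiplicity. Let $\Pi$ be the associated Riesz projection, which is real. The spectral radius formula gives \eqref{dich}.
\end{proof}

From now on, we fix $K\ge6$ so large that Proposition \ref{energy} holds and Proposition \ref{semi} holds with $k=K-1$. Write $\e_0:=\e(s_0)$.

\begin{proposition}\label{cond}
Let $s_0$ be large. Let $f$ be a radial solution on $[s_0,s_1]$ with $\nm{h(s_0)}_K\le\e_0^{4/5}$, and suppose that $\nm{\Pi W}_{K-1}\le3\e^{3/4}$ on $[s_0,s_1]$. Then, for $s\in[s_0,s_1]$ and with constants independent of $s_1$,
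\begin{align}\label{concl}
\nm{h(s)}_K\ls\e(s)^{1/2},\qquad \int_s^{\min\{s+1,s_1\}}\nm{\mathcal R}_{K-1}\,\ud s'\ls\e(s).
\end{align}
\end{proposition}

\begin{proof}
The bounds \eqref{boot} hold strictly at $s_0$. We work on the largest interval on which they hold. Since $\delta<1$, \eqref{EE} and Gronwall's inequality give $\ee\ls\e$. Integrating \eqref{EE} over an interval of length at most one, starting at $s$, we get $\int\nm G_K^2\ls\e(s)^2$. With \eqref{R}, this proves \eqref{concl} on the interval under consideration. By Duhamel's formula and \eqref{dich},
\[
\nm{(1-\Pi)W(s)}_{K-1}\ls e^{-\frac7{10}\delta(s-s_0)}\e_0^{4/5}+\int_{s_0}^se^{-\frac7{10}\delta(s-s')}\nm{\mathcal R}_{K-1}\ud s'\ls\e(s)^{7/10}.
\]
Hence $\nm W_{K-1}\ls\e^{7/10}$ and $\nm h_K\ls\e^{1/2}$. For large $s_0$ these bounds strictly improve \eqref{boot}. So the interval is all of $[s_0,s_1]$.
\end{proof}

\section{Proof of the Main Theorem}\label{S6}

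\begin{proof}[Proof of Theorem \ref{thm}]
We first select the datum, and then return to the original variables.

\paragraph{Initial Data:}
Smooth radial fields are dense in the radial subspace of $H^{K-1}(B)$, and $\Pi$ has finite rank. So there is a linear map $\xi\mapsto W_\xi$ from $\operatorname{ran}\Pi$ to the smooth radial fields on $\bar B$ with $\Pi W_\xi=\xi$. For $\xi$ in the ball
\[
\mathcal B:=\{\xi\in\operatorname{ran}\Pi:\nm\xi_{K-1}\le\e_0^{9/10}\},
\]
let $f$ be the maximal solution of \eqref{resc} with
\begin{align}\label{data}
f(s_0)=\m\exp(\chi\cdot W_\xi).
\end{align}
For large $s_0$ we have $|\chi\cdot W_\xi|\le\frac14(1+\theta)$. Since $w\le\m^{-1}$, Taylor's formula gives $\nm{h(s_0)-\ek W_\xi}_K\ls\nm\xi_{K-1}^2$. Consequently,
\begin{align}\label{init}
\nm{h(s_0)}_K\le\e_0^{4/5},\qquad \nm{\Pi W(s_0)-\xi}_{K-1}\ls\e_0^{9/5}.
\end{align}

\paragraph{Control of the Unstable Modes:}
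Let
\[
\mathcal N(s):=\sup_{s_0\le s'\le s}\e(s')^{-3/4}\nm{\Pi W(s')}_{K-1},
\]
so that $\mathcal N(s_0)<1$. By Proposition \ref{cond} and Lemma \ref{Lloc}, the solution continues and satisfies \eqref{concl} as long as $\mathcal N\le3$. Set $\varkappa(s):=\min\{1,(2-\mathcal N(s))_+\}$, extended by zero beyond the lifespan. By \eqref{dich} and \eqref{concl},
\begin{align}\label{tail}
\int_s^\infty\varkappa(s')\nm{S(s-s')\Pi\mathcal R(s')}_{K-1}\ud s'\ls\sum_{j\ge0}e^{\frac34\delta j}\e(s+j)\ls\e(s).
\end{align}
Define
\[
\Psi(\xi):=\xi-\Pi W(s_0)-\int_{s_0}^\infty\varkappa(s')S(s_0-s')\Pi\mathcal R(s')\,\ud s' .
\]
By \eqref{init} and \eqref{tail}, $\nm{\Psi(\xi)}_{K-1}\ls\e_0$. So $\Psi$ maps $\mathcal B$ into itself.

The map $\Psi$ is continuous. Indeed, fix $s'$ and $\xi$. If the solution exists at time $s'$, the integrand is continuous at $\xi$ by Lemma \ref{Lloc}. If it does not, then $\mathcal N$ exceeds $3$ at an earlier time, and the integrand vanishes for all nearby parameters. The integrand is uniformly bounded on bounded intervals, and the sum in \eqref{tail} shows that the integral converges uniformly.

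By Brouwer's theorem, $\Psi$ has a fixed point. Take this $\xi$. As long as $\mathcal N(s)\le1$, we have $\varkappa=1$ on $[s_0,s]$, and Duhamel's formula gives
\[
\Pi W(s)=-\int_s^\infty\varkappa(s')S(s-s')\Pi\mathcal R(s')\,\ud s' .
\]
By \eqref{tail}, $\nm{\Pi W(s)}_{K-1}\le C\e\le\frac12\e^{3/4}$. Hence $\mathcal N$ never reaches $1$. The solution exists for all $s\ge s_0$ and satisfies \eqref{est}.

\paragraph{Return to the Original Variables:}
For $|x|\le T$, the datum \eqref{data} is a local Maxwellian with smooth parameters. Its vector $(\beta^0,\beta)$ is future timelike because $W_\xi$ is small. The set of future timelike vectors is open and convex. So the parameters extend smoothly to $\R^3$, with $\beta^0>|\beta|$ and with the values $(0,1,0)$ for $|x|\ge2T$. This defines $F_0$, and $f$ defines a mild solution $F$ in $\mathcal K$.

Since $w\ge e^{\kappa|p|}$, Sobolev embedding and \eqref{est} give $\sup_y\int|h|\,\ud p\ls\e^{1/2}$. Also $\int\m\,\ud p=8\pi\Theta^3u^0+O(m)$ and $\int F\,\ud p=e^{3bs}\int f\,\ud p$. This proves \eqref{dens}.

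\paragraph{Uniqueness and Positivity:}
Let $\tilde F$ be another mild solution in $\mathcal K$. Let $D(t)$ be the $L^1$ norm of $(F-\tilde F)(t)$ on $\{|x|\le T-t\}\times\R^3$. Backward characteristics stay in $\mathcal K$, and both densities are bounded for $t\le T'<T$. So \eqref{L1} gives $D(t)\le C(T')\int_0^tD$ for $t\le T'$, and $D=0$.

Let $Q_1^+$ be the gain term and write $F=F_+-F_-$. Along characteristics,
\[
(\p_t+\hp\cdot\nabla_x)F_-\le Q_1^+[F_+,F_-]+Q_1^+[F_-,F_+]+2F_-\int|F|\,\ud q .
\]
The same $L^1$ argument gives $F_-=0$.

Finally, any mild solution on $[0,T)\times\R^3$ restricts to a mild solution in $\mathcal K$. It therefore equals $F$ there, and by \eqref{dens} its density is unbounded near $(T,0)$.
\end{proof}

\appendix
\section{Appendix: Construction of the Profile}

In this part we prove Proposition \ref{profile}. Symbols introduced here are local to the appendix. We use two classical facts.
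\begin{itemize}
\item \emph{Briot--Bouquet theorem} (see \cite{Hille}). Let $\mathcal G$ be analytic near $(0,z_0)$, with $\mathcal G(0,z_0)=0$. Every formal power series solution of $\xi z'=\mathcal G(\xi,z)$ with $z(0)=z_0$ converges near $0$. If $\p_z\mathcal G(0,z_0)$ is not a positive integer, there is exactly one such series, and it depends analytically on analytic parameters.
\item \emph{Pringsheim's theorem.} A power series with nonnegative coefficients and finite radius of convergence $\tau_0>0$ has no analytic continuation across the point $\tau_0$.
\end{itemize}

Write $v=\tanh\eta$, $H=\log\Theta$ and $a=1-b\in(c,1)$. For radial flows, put
\[
D=\cosh\eta\,\p_t+\sinh\eta\,\p_{|x|},\qquad D_\perp=\sinh\eta\,\p_t+\cosh\eta\,\p_{|x|}.
\]
Then \eqref{euler} is equivalent to
\[
D\eta+D_\perp\log\vartheta=0,\qquad 3D\log\vartheta+D_\perp\eta+\frac{2\sinh\eta}{|x|}=0 .
\]
For the ansatz \eqref{ansatz}, these equations become
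\begin{align}\label{A1}
(r+v)\eta'+(1+rv)H'=-bv,\qquad (1+rv)\eta'+3(r+v)H'=-3b-\frac{2v}r .
\end{align}
The first equation determines $H$ up to a constant, and $H$ is smooth and even if $\eta$ is smooth and odd. Eliminating $H'$ leaves
\begin{align}\label{A2}
\big((1+rv)^2-3(r+v)^2\big)\eta'=-3b(1-v^2)-\frac{2v(1+rv)}r .
\end{align}
For $0<r<1$ we have $U=\tanh(\eta+\operatorname{artanh}r)$, and \eqref{A2} is equivalent to
\begin{align}\label{ODE}
r(1-r^2)(1-3U^2)U'=(1-U^2)N,\qquad N(r,U):=3ar(1-U^2)-2U .
\end{align}
Both sides vanish at the sonic point $(r_*,c)$, where $r_*=c/a$. On the line $U=ar$ we have $N=ar(1-3U^2)$. Therefore
\begin{align}\label{barrier}
U=ar,\quad 0<r<1,\quad r\ne r_*\quad\Longrightarrow\quad U'=a\,\frac{1-a^2r^2}{1-r^2}>a .
\end{align}

\begin{lemma}\label{inner}
Equation \eqref{ODE} has an odd analytic solution $U^i$ on $(-r_*,r_*)$ with $(U^i)'(0)=a$, which depends continuously on $a$. On $(0,r_*)$ it satisfies $ar<U^i<c$, $N>0$ and $(U^i)'>0$.
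\end{lemma}

\begin{proof}
Near $r=0$ the equation is $rU'=3ar-2U+\cdots$, so the Briot--Bouquet theorem applies. The solution is odd by uniqueness, and $U^i=ar+\frac15a(1-a^2)r^3+\cdots$. Thus $U^i>ar$ and $N>0$ for small $r>0$.

Since $N(r,c)=2(ar-c)$, the inequality $N\ge0$ keeps $U^i$ strictly below $c$ on compact subsets of $[0,r_*)$. The inequality $U^i>ar$ persists by \eqref{barrier}. At a first zero of $N$ we would have $U'=0$ and $\frac{\ud}{\ud r}N=3a(1-U^2)>0$, which is impossible. So the solution continues up to $r_*$ with the stated properties.
\end{proof}

Let $U_0\in(c,a)$ be the root of $N(1,U_0)=0$. It tends to $c$ as $a\downarrow c$. We introduce two decreasing changes of variables,
\begin{align}
\tau=\frac{1-r}{1+r},\qquad U=\frac{U_0(1-Y)}{1-U_0Y},
\end{align}
and denote the sonic point by $(\tau_*,Y_*)\in(0,1)^2$.

\begin{lemma}\label{sep}
If $a$ is close enough to $c$, then \eqref{ODE} has a solution $U^s$ on $(r_*,1]$ given by a series $Y=\sum_{n\ge1}Y_n\tau^n$ with all $Y_n>0$. Its radius of convergence is exactly $\tau_*$. On $(r_*,1)$ we have $c<U^s<ar$ and $N<0$.
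\end{lemma}

\begin{proof}
In terms of $\tau$, equation \eqref{ODE} reads
\begin{align}\label{ODE2}
\tau\frac{\ud}{\ud\tau}\log\big(U(1-U^2)\big)+\frac{3a(1-U^2)}{2U}=\frac{1+\tau}{1-\tau}.
\end{align}
Let $U_1:=2U_0/(1+U_0)\in(U_0,1)$. Then $U(1-U^2)$ is a constant multiple of $(1-Y)(1-U_1Y)(1-U_0Y)^{-3}$. Hence, for $|Y|<1$,
\begin{align*}
\log\big(U(1-U^2)\big)&=\text{const}-\sum_{k\ge1}\frac{\alpha_k}kY^k,&\alpha_k&:=1+U_1^k-3U_0^k,\\
\frac{3a(1-U^2)}{2U}&=\frac{1-U_1Y}{(1-Y)(1-U_0Y)}=\sum_{k\ge0}\beta_kY^k,&\beta_k&:=\frac{1+U_0^{k+1}}{1+U_0}.
\end{align*}
We have $\alpha_1=(1-3U_0^2)/(1+U_0)<0$. The Briot--Bouquet theorem, with exponent $\beta_1/\alpha_1<0$, gives an analytic solution with $Y(0)=0$. If $[\,\cdot\,]_n$ denotes the coefficient of $\tau^n$, then
\begin{align}\label{rec}
\big(\beta_1+n|\alpha_1|\big)Y_n=2+\sum_{k=2}^n\Big(\frac nk\alpha_k-\beta_k\Big)[Y^k]_n .
\end{align}

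\paragraph{Positivity:}
In the limit $U_0=c$, $U_1=\sqrt3-1$, we have
\[
Y_1=\tfrac12(3+\sqrt3)<2.4,\qquad \alpha_2=4-2\sqrt3>0.53,\qquad \beta_2=\tfrac43-c<0.76,
\]
\[
\alpha_3=6\sqrt3-9-c>0.8,\qquad \beta_3=\tfrac{10}{9(1+c)}<0.71,\qquad 1-2U_0^4=\tfrac79 .
\]
For $a$ near $c$, the following strict inequalities therefore hold:
\[
2+(\alpha_2-\beta_2)Y_1^2>0,\qquad \tfrac32\alpha_2>\beta_2,\qquad \alpha_3>\beta_3,\qquad 1-2U_0^4>\beta_3 .
\]
The first one gives $Y_2>0$. The last one gives $\alpha_k\ge1-2U_0^4>\beta_k$ for all $k\ge4$. So for $n\ge3$, every factor $\frac nk\alpha_k-\beta_k$ in \eqref{rec} is positive. By induction, all $Y_n>0$.

\paragraph{Upper Bound for the Radius:}
Let $\tau_0$ be the radius of convergence. We claim that $Y<Y_*$ on $[0,\tau_0)$. Otherwise $Y_*<Y(\tau)<1$ for some $\tau<\tau_0$. There $0<U<c$, so
\[
\sum_{k\ge1}\alpha_kY^{k-1}=-\frac{1-3U^2}{U(1-U^2)}\frac{\ud U}{\ud Y}>0 .
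\]
Put $\gamma_j:=\sum_{k=2}^{j+1}\alpha_k[Y^{k-1}]_j>0$. The last inequality shows that $\sum_{j=1}^J\gamma_j\tau^j>|\alpha_1|$ for some $J$. For $n>2J$, keeping only the products with one index at least $n-J$ gives
\[
[Y^k]_n\ge k\sum_{j=1}^J[Y^{k-1}]_jY_{n-j}.
\]
Insert this in the terms of \eqref{rec} with $k\le J+1$, and discard the others. We get
\[
\big(|\alpha_1|+O(n^{-1})\big)Y_n\ge\sum_{j=1}^J\gamma_jY_{n-j}.
\]
Hence $Y_n\tau^n\ge\min_{1\le j\le J}Y_{n-j}\tau^{n-j}$ for all large $n$. So $Y_n\tau^n$ is bounded below by a positive number, which contradicts $\tau<\tau_0$. The claim is proved.

Thus $U^s>c$ for $0\le\tau<\min\{\tau_0,1\}$. Also $U^s(1)=U_0<a$, and by \eqref{barrier} the inequality $U^s<ar$ persists as $r$ decreases. So $ar>c$ throughout, which means $\tau_0\le\tau_*$.

\paragraph{Lower Bound for the Radius:}
The function $U^s$ has positive derivative in $r$, so $N<0$ by \eqref{ODE}. Suppose $\tau_0<\tau_*$. Since $N(r,c)>0$ for $r>r_*$, the limit of $U^s$ at $\tau_0$ exceeds $c$. Then \eqref{ODE} is regular there, and the solution continues analytically. This contradicts Pringsheim's theorem.
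\end{proof}

\begin{lemma}\label{sonic}
For a sequence $a\downarrow c$, the solution $U^i$ continues analytically across $r_*$ with positive derivative. The continuation exceeds $U^s$ immediately to the right of $r_*$.
\end{lemma}

\begin{proof}
We take $a$ close to $c$ throughout.

\paragraph{Local Form:}
Put $\xi=\tau-\tau_*$ and $Y=Y_*+\iota\xi z$. The constant $\iota>0$ is chosen so that, at $\xi=0$, the value $z$ corresponds to the slope $\ud U/\ud r=az$. Near the sonic point,
\[
N=2a(r-r_*)-4(U-c)+\cdots,\qquad 1-3U^2=-6c(U-c)+\cdots .
\]
Therefore \eqref{ODE} becomes $\xi z'=\mathcal G(\xi,z)$. Here $\mathcal G$ is analytic in $(\xi,z,a)$ for small $\xi$ and $z\in[\frac13,\frac32]$, and
\[
\mathcal G(0,z)=\Gamma\Big(2-\frac1z\Big)-z=\frac{(z-z_-)(z_+-z)}z,\qquad \Gamma:=\frac{2}{3(1-r_*^2)},\qquad z_\pm:=\Gamma\pm\sqrt{\Gamma^2-\Gamma}.
\]
We have $z_-\in(\frac12,1)$. The exponent $\rho:=\p_z\mathcal G(0,z_-)=z_+/z_--1$ increases continuously to $\infty$ as $a\downarrow c$. We use $\rho$ as the parameter.

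The solution $U^i$ corresponds to some $z^i$ on $\xi>0$, and $U^s$ to some $z^s$ on $\xi<0$. Both solutions lie between the curves $N=0$ and $U=ar$, whose slopes at the sonic point are $a/2$ and $a$. So $z^i,z^s\in[\frac13,\frac32]$ for small $|\xi|$. On this interval $(z_+-z)/z\ge2$ when $\rho$ is large. Integrating
\[
\xi(z-z_-)'=\frac{z_+-z}{z}(z-z_-)+O(\xi)
\]
towards $\xi=0$ gives $z=z_-+O(\xi)$ for both solutions, locally uniformly in $\rho$.

\paragraph{Expansion:}
The coefficients of a formal solution with $z_0=z_-$ obey $(j-\rho)z_j=P_j(\rho)$. Here $P_j$ is the coefficient of $\xi^j$ in $\mathcal G(\xi,\mathsf p_j)$, and $\mathsf p_j:=\sum_{l<j}z_l\xi^l$. Both $\mathsf p_n$ and $P_n$ are continuous for $\rho>n-1$.

Let $z=z_-+O(\xi)$ be a solution on one side of $0$. By the mean value theorem, $\Delta:=z-\mathsf p_n$ satisfies
\[
\xi\Delta'=\big(\rho+\xi\sigma(\xi)\big)\Delta+P_n\xi^n+O(\xi^{n+1})
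\]
with $\sigma$ bounded. With $E(\xi):=\exp(-\int_0^\xi\sigma)=1+O(\xi)$, this becomes
\begin{align}\label{star}
\big(|\xi|^{-\rho}E\,(z-\mathsf p_n)\big)'=|\xi|^{-\rho}\xi^{n-1}\big(P_n+O(\xi)\big).
\end{align}
For $z^i$, the bounds are locally uniform in $\rho>n-1$. The difference of two such solutions obeys the homogeneous version of \eqref{star}. So it vanishes identically if it is $o(|\xi|^\rho)$. We draw two conclusions.
\begin{enumerate}
\item[(i)] If $n-1<\rho<n$, then $z=\mathsf p_n+\mathcal C[z]\,|\xi|^\rho+o(|\xi|^\rho)$ for a number $\mathcal C[z]$. It vanishes exactly when $z$ is the analytic solution.
\item[(ii)] If $\rho=n$, then $z=\mathsf p_n+P_n\xi^n\log|\xi|+\ell\,\xi^n+o(\xi^n)$ for some $\ell$. If $P_n(n)=0$, every $\ell$ is attained by a formal solution, which converges. So $z$ is analytic in that case.
\end{enumerate}

\paragraph{Signs:}
By Lemma \ref{sep} and Pringsheim's theorem, $z^s$ is not analytic at $0$. So $\mathcal C[z^s]\ne0$ in case (i), and $P_n(n)\ne0$ in case (ii).

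All derivatives of $Y=Y_*+\iota\xi z^s$ are positive. Hence its $(n+1)$-th forward difference at the points $\xi=-(n+2)t,\dots,-2t,-t$ is positive for small $t>0$. This difference annihilates $Y_*+\iota\xi\mathsf p_n$. In case (ii) it equals
\[
\iota(n+1)!\,P_nt^{n+1}\log t+O(t^{n+1}).
\]
In case (i) it equals $-\iota\,\mathcal C[z^s]\,(d+o(1))\,t^{\rho+1}$. Here $d\ne0$ has the sign of the $(n+1)$-th derivative of $|\xi|^{\rho+1}$ on $\xi<0$, which is $(-1)^{n+1}$. Letting $t\to0$, we obtain for all large $n$
\begin{align}\label{signs}
P_n(n)<0,\qquad\text{and}\qquad (-1)^n\,\mathcal C[z^s]>0\quad\text{for }n-1<\rho<n .
\end{align}

\paragraph{Shooting:}
Fix a large odd $n$, and let $\mathcal C(\rho):=\mathcal C[z^i]$ for $\rho\in(n-1,n)$. Integrate \eqref{star} from $0$ to a small $\xi_0>0$, chosen locally uniformly in $\rho$. By continuous dependence and dominated convergence, $\mathcal C$ is continuous. Moreover, by \eqref{signs},
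\[
\mathcal C(\rho)=-\frac{P_n(\rho)}{n-\rho}\,\xi_0^{\,n-\rho}+O(1)\longrightarrow+\infty\qquad\text{as }\rho\uparrow n .
\]
Near $\rho=n-1$, we integrate \eqref{star} with index $n-1$ from $\xi$ to $\xi_0$. Since $z_{n-1}=P_{n-1}(\rho)/(n-1-\rho)$, this gives
\[
\xi^{-\rho}E\,(z^i-\mathsf p_{n-1})=z_{n-1}\big(\xi^{n-1-\rho}-\xi_0^{\,n-1-\rho}\big)+O(1),
\]
uniformly in $\xi$ and $\rho$. Subtract $z_{n-1}\xi^{n-1-\rho}E$ and let $\xi\to0$. By \eqref{signs}, $z_{n-1}\to+\infty$ as $\rho\downarrow n-1$, so
\[
\mathcal C(\rho)=-z_{n-1}\,\xi_0^{\,n-1-\rho}+O(1)\longrightarrow-\infty .
\]
Hence $\mathcal C$ has a zero in $(n-1,n)$. At this zero, $U^i$ is analytic at $r_*$, with slope $az_->0$. Since $n$ is odd, $\mathcal C[z^s]<0$. For small $\xi<0$, the $Y$-value of $U^s$ therefore exceeds that of the analytic solution. Equivalently, the analytic solution exceeds $U^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
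Take $a$ from Lemma \ref{sonic} with $a<\frac23$, so that $b=1-a>\frac13$. This is possible because $c<\frac23$. Let $U$ be the analytic continuation of $U^i$. With $r=\tanh\zeta$ and $U=\tanh\psi$, equation \eqref{ODE} becomes
\[
\frac{\ud\psi}{\ud\zeta}=\mathcal H(\zeta,\psi):=\frac{2U\coth\zeta-3a(1-U^2)}{3U^2-1}.
\]
Solutions cannot cross, so $U>U^s>c$ for $r>r_*$. Since $U^s$ is increasing, $\mathcal H$ stays bounded along the solution once it has left the sonic point. Hence $\psi$ exists for all larger $\zeta$.

Suppose that $U<U_0$ for all $\zeta$. Then $U$ and $U^s$ both tend to $U_0$, and $\psi-\psi^s>0$ tends to zero. But $\p_\psi\mathcal H>0$ for $\zeta$ large and $U$ near $U_0$, so $\psi-\psi^s$ is eventually increasing. This is a contradiction.

So $U$ reaches $U_0$. For $U\ge U_0$ we have $\mathcal H>U-\frac32a(1-U^2)\ge0$, and this lower bound increases with $U$. Thus $\psi$ grows at least linearly, and $\mathcal H-1$ decays exponentially in $\zeta$. Consequently $\eta=\psi-\zeta$ has a finite limit as $r\uparrow1$.

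At $r=1$, the coefficient of $\eta'$ in \eqref{A2} is $-2(1+v)^2\ne0$. So $\eta$ extends smoothly to $r=1$, and $|v|<1$ on $[0,1]$. By Lemma \ref{inner}, $v$ is odd and $v'(0)=a-1=-b$. We recover $\Theta$ from \eqref{A1}. Finally, \eqref{mono} follows from Lemmas \ref{inner} and \ref{sonic}, from $U>U^s$, and from $U(1)=1$.
\end{proof}

\end{document}
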